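\documentclass[reqno]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bq}{\boldsymbol q}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Full rank linear subvarieties of strata of meromorphic differentials}
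\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linear subvarieties of strata of meromorphic differentials are the analogues of $\mathrm{GL}^+(2,\RR)$-orbit closures of translation surfaces. The simplest ones are the generalized strata, which are cut out by linear conditions on the residues. We prove that every linear subvariety of full rank that contains a non-hyperelliptic curve is a connected component of a generalized stratum. There is no restriction on the zeroes, the poles or the residue conditions. We also find the equations of the hyperelliptic exceptions in genus at least three, and we prove a similar theorem for quadratic differentials. Without poles, the argument gives a short algebraic proof of the theorem of Mirzakhani and Wright in genus at least three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu=(a_1,\dots,a_m,-b_1,\dots,-b_n)$ be a tuple of integers with sum $2g-2$, where $m\ge1$, $n\ge0$, $a_i\ge0$ and $b_j\ge1$. The stratum $\cH(\mu)$ parametrizes compact Riemann surfaces $X$ of genus $g$ with distinct labeled points $\bz=\{z_1,\dots,z_m\}$ and $\bp=\{p_1,\dots,p_n\}$, together with a differential $\omega$ such that
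\[
\operatorname{div}(\omega)=\sum_i a_iz_i-\sum_j b_jp_j .
\]
Period coordinates identify $\cH(\mu)$ locally with $H^1(X\setminus\bp,\bz;\CC)$. Evaluation on small loops around the poles gives a linear map
\[
\Res\colon H^1(X\setminus\bp,\bz;\CC)\longrightarrow\CC^n
\]
with kernel $H^1(X,\bz;\CC)$. Thus $\Res\omega$ is $2\pi i$ times the vector of residues of $\omega$.

For a linear subspace $R$ of the image of $\Res$, let $\cH(\mu^R)$ be the locus where $\Res\omega\in R$. We call it a \emph{generalized stratum}. If it is nonempty, it is a smooth orbifold, and
\begin{equation}\label{eq:dim}
\dim\cH(\mu^R)=2g+m-1+\dim R .
\end{equation}
When $R$ is defined by a partition of the poles, with residue sum zero on each part, Lee and Wong \cite{LW} classified the connected components, apart from the residueless case in genus zero.

A \emph{linear subvariety} is an irreducible closed algebraic subvariety $M\subset\cH(\mu)$ which, in period coordinates, is locally a finite union of linear subspaces defined over $\RR$. For $n=0$ these are the $\mathrm{GL}^+(2,\RR)$-orbit closures, by Eskin--Mirzakhani--Mohammadi \cite{EMM} and Filip \cite{Fi}. For $n>0$ algebraicity has to be assumed, by an example of Bakker and Mullane \cite[Appendix]{MM}. If $R$ is defined over $\RR$, the components of $\cH(\mu^R)$ are linear subvarieties. In this paper, we show that in full rank there are no other examples outside the hyperelliptic locus.

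For holomorphic strata, the orbit closures of full rank were classified by Mirzakhani and Wright \cite{MW}, and marked points on strata were classified by Apisa \cite{Ap}. Apisa and Wright \cite{AW} extended the classification to rank at least $g/2+1$. These proofs rely on deformations of cylinders, and a flat surface with poles need not contain a cylinder. In meromorphic strata, the boundary and the equations of a linear subvariety are studied in \cite{Be1,BDG}. M\"oller and Mullane \cite{MM} treat Teichm\"uller curves in hyperelliptic components, and Benirschke \cite{Be2} constructs exceptional examples with simple poles.

Our proof studies the image $Y$ of $M$ in $\cM_{g,m}$, so it remembers the zeroes and forgets the poles. Suppose that $M$ satisfies $k\ge1$ equations besides its residue conditions. There are three steps:
\begin{itemize}
\item A maximum principle shows that the poles cannot move once the zeroes, the residues and one leading coefficient are fixed. Hence $\codim Y\le g+k-1$.
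\item The $k$ equations give logarithmic differentials with constant periods. Their products with holomorphic differentials are conormal to $Y$. Hence $\codim Y\ge g+k-1$.
\item Equality forces $Y$ to be a locus of hyperelliptic curves or a double ramification locus. We exclude double ramification loci of degree at least three by degenerating to a trigonal curve and counting residueless differentials on it.
\end{itemize}

The link between linear equations and torsion divisors in the second step goes back to M\"oller \cite{Mo1} and Filip \cite{Fi}. Tangent spaces of linear subvarieties of holomorphic strata were studied by Hodge theory in \cite{Mo2}. Closest to our second step is the work of Yang \cite{Ya}, who bounds rank and rel in holomorphic strata using products of differentials and the fibers of the map to $\cM_g$. The use of real periods and harmonic functions in the first step is in the spirit of Grushevsky and Krichever \cite{GK}.

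\subsection{Main theorems}

Let $T\subset H^1(X\setminus\bp,\bz;\CC)$ be the tangent space of $M$ at a smooth point. The subspace $R=\Res(T)$ does not depend on the point, and $\cH(\mu^R)$ is the smallest generalized stratum containing $M$. Throughout the paper we write
\[
T_0=T\cap H^1(X,\bz;\CC),\qquad \rho=\dim R,\qquad k=\dim\cH(\mu^R)-\dim M .
\]
So $k=0$ if and only if $M$ is a connected component of $\cH(\mu^R)$.

\begin{definition}
A linear subvariety $M$ has \emph{full rank} if $T_0\to H^1(X;\CC)$ is surjective. Equivalently, the only linear relations among the absolute periods on $M$ are relations among the residues.
\end{definition}

\begin{theorem}\label{thm:main}
Let $M\subset\cH(\mu)$ be a linear subvariety of full rank. If some curve in $M$ is non-hyperelliptic of genus $g\ge3$, then $M$ is a connected component of the generalized stratum $\cH(\mu^R)$.
\end{theorem}

Over the hyperelliptic locus, the only further equations are those given by the involution.

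\begin{theorem}\label{thm:hyp}
Let $g\ge3$, and let $M$ be a linear subvariety of full rank with $k\ge1$. Then every curve in $M$ has a hyperelliptic involution $\iota$, and the following hold.
\begin{itemize}
\item[(i)] There is an $\iota$-invariant subset $\bz'\subset\bz$ with $k+1$ orbits such that $T_0$ is the annihilator in $H^1(X,\bz;\CC)$ of the cycles $\gamma+\iota\gamma$, where $\gamma$ runs over the paths with endpoints in $\bz'$.
\item[(ii)] If $\rho>n-g$, for example if there are no residue conditions, then $\iota^*\omega=-\omega$ on $M$.
\end{itemize}
\end{theorem}

In genus one there are other examples, such as a flat torus with two marked points whose difference is torsion. No exceptions occur in any genus if enough residues are free.

\begin{theorem}\label{thm:res}
Let $g\ge0$, and let $M$ be a linear subvariety of full rank with $\rho>n/2$. Then $M$ is a connected component of $\cH(\mu^R)$.
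\end{theorem}

The bound is sharp. Hyperelliptic loci with two Weierstrass zeroes and with poles in conjugate pairs have $\rho=n/2$ and $k=1$.

Now let $\widetilde{\mathcal Q}\subset\cH(\mu)$ be the locus of canonical double covers of a stratum of quadratic differentials, with poles of any order. We assume that the deck involution preserves $\bz$, and we denote anti-invariant parts by a minus sign.

\begin{theorem}\label{thm:quad}
Suppose that the quadratic differentials have at least six singularities of odd order. Let $M\subset\widetilde{\mathcal Q}$ be a linear subvariety such that $T_0\to H^1(X;\CC)^-$ is surjective. Then $M$ is an irreducible component of $\widetilde{\mathcal Q}\cap\cH(\mu^R)$.
\end{theorem}

For surfaces of finite area this is covered by \cite{AW}. The last statement has no hypothesis on the rank.

\begin{corollary}\label{cor:dom}
Let $g\ge3$, and let $M$ be a linear subvariety that dominates $\cM_g$. Then either $M$ is a connected component of a generalized stratum, or a general differential in $M$ has an elementary integral, that is,
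\[
\omega=df+\sum_j\lambda_j\,d\log F_j
\]
for some constants $\lambda_j$ and rational functions $f,F_j$ on $X$.
\end{corollary}

Our method does not settle two points in full rank: genus two with $\rho\le n/2$, and the symmetry of $\omega$ in Theorem~\ref{thm:hyp} when $\rho\le n-g$. We expect the following.

\begin{conjecture}
Both conclusions of Theorem~\ref{thm:hyp} hold for all $g\ge2$ and all $\rho$.
\end{conjecture}

\subsection{Structure of the paper}
\begin{itemize}
\item In Section~\ref{sec:zero}, we study families of differentials with fixed zeroes and bound $\codim Y$ from above.
\item In Section~\ref{sec:log}, we prove the matching lower bound.
\item In Section~\ref{sec:hyp}, we treat hyperelliptic curves and quadratic differentials.
\item In Section~\ref{sec:nonhyp}, we prove Theorem~\ref{thm:main}, assuming a statement about double ramification loci. We also prove Corollary~\ref{cor:dom} and Theorem~\ref{thm:res}.
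\item In Section~\ref{sec:DR}, we prove the statement about double ramification loci.
\end{itemize}

\subsection{Motivation and future work}

The boundary of an orbit closure in the multi-scale compactification is linear on each level \cite{Be1}, and the lower levels are meromorphic. An inductive classification of orbit closures through this boundary therefore calls for a classification of linear subvarieties with poles. Residue conditions cannot be avoided there, since the global residue condition imposes them. Theorem~\ref{thm:main} reduces the non-hyperelliptic full rank case to the problem of listing the components of generalized strata, which is the problem addressed in \cite{LW}.

Apisa and Wright \cite{AW} ask whether every orbit closure of rank at least three is a locus of covers. The same question can be asked with poles, with generalized strata in place of strata. We do not answer either question. A natural next case is that of meromorphic linear subvarieties of rank at least $g/2+1$.

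\section{Differentials with fixed zeroes}\label{sec:zero}

In this section, we bound the fibers of the forgetful map $\pi\colon M\to\cM_{g,m}$ that sends a point of $M$ to $(X,\bz)$. We denote the closure of its image by $Y$. We assume only that $T_0$ has nonzero image in $H^1(X;\CC)$. In particular $g\ge1$. Here and below we add a level structure whenever a universal family is needed.

\subsection{Real residues}

\begin{lemma}\label{lm:real}
There is a differential $\omega$ in $M$ such that $\Res\omega\in\RR^n$ and some absolute period of $\omega$ is not real.
\end{lemma}

\begin{proof}
For $n=0$ any point of $M$ will do. Let $n\ge1$. Take a smooth point of $M$, and rotate it so that it has no vertical saddle connection. By \cite[Section 3]{Bo}, such a surface is an infinite zippered rectangle. This means that it is glued from half-planes and half-infinite cylinders along segments with periods $\zeta_e$, where $\operatorname{Re}\zeta_e>0$. The $\zeta_e$ are period coordinates, and the same gluing defines a holomorphic map
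\[
U=\{\zeta:\operatorname{Re}\zeta_e>0\text{ for all }e\}\longrightarrow\cH(\mu).
\]
The preimage of $M$ is a closed analytic subset of $U$. It contains an open subset of the convex set $T\cap U$, so it contains $T\cap U$. Since $T$ is defined over $\RR$, there is a real vector $v\in T_0$ with nonzero image in $H^1(X;\RR)$. The point $\operatorname{Re}\zeta+iv$ lies in $T\cap U$ and has the required properties.
\end{proof}

\subsection{Moving the poles}

Fix $(X,\bz)$ and a local coordinate $t$ centered at $z_1$. For a differential $\omega$ of type $\mu$ with zeroes $\bz$, let $\ell(\omega)\ne0$ be the coefficient of $t^{a_1}dt$ in $\omega$.

Let $B$ be a smooth connected projective curve, and let $\omega_s$ be an algebraic family of such differentials, defined for $s$ in a dense open subset of $B$. The poles extend to morphisms $p_j\colon B\to X$. Put
\[
D_s=\sum_ia_iz_i-\sum_jb_jp_j(s),\qquad s\in B .
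\]

\begin{lemma}\label{lm:extend}
Let $s_0\in B$ and $J=\{j:p_j(s_0)=z_1\}$. Near $s_0$ there is a holomorphic family of nonzero differentials $\eta_s$ with divisor $D_s$, such that
\[
\omega_s=\lambda(s)\eta_s,\qquad \lambda(s)=\ell(\omega_s)\prod_{j\in J}t(p_j(s))^{b_j}.
\]
\end{lemma}

\begin{proof}
The line bundle $K_X(-D_s)$ is trivial for general $s$, and hence for all $s$. So the corresponding line bundle on $X\times B$ is pulled back from $B$. A local generator is a family $\eta_s$ with divisor $D_s$. Near $(z_1,s_0)$ we have
\[
\eta_s=u(t,s)\,t^{a_1}\prod_{j\in J}\bigl(t(p_j(s))-t\bigr)^{-b_j}\,dt,
\]
where $u$ is holomorphic and nowhere zero. Rescale $\eta_s$ so that $u(0,s)=1$, and compare the coefficients of $t^{a_1}dt$ in $\omega_s$ and $\eta_s$.
\end{proof}

\begin{lemma}\label{lm:rigid}
Suppose that $\ell(\omega_s)$ is constant, that $\Res\omega_s$ is real, and that the family is not constant. Then all absolute periods of all $\omega_s$ are real.
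\end{lemma}

\begin{proof}
By Lemma~\ref{lm:extend}, the family extends holomorphically to the complement of the graphs of the $p_j$ in $X\times B$. Let $\gamma\in H_1(X;\ZZ)$. Since $\Res\omega_s$ is real, the number
\[
h_\gamma(s)=\operatorname{Im}\int_\gamma\omega_s
\]
does not depend on the representative of $\gamma$ in the complement of the poles. Near any $s_0\in B$ we can use a fixed representative that avoids the points $p_j(s_0)$. So $h_\gamma$ extends to a harmonic function on $B$, and it is constant.

A differential is determined by its divisor and by $\ell$. Hence some $p_j$ is nonconstant, and $p_j(s_0)=z_1$ for some $s_0\in B$. Then $\lambda(s_0)=0$ in Lemma~\ref{lm:extend}, so $h_\gamma(s_0)=0$.
\end{proof}

A differential is \emph{residueless} if all its residues vanish. Let $\cS_N\subset\cM_{g,m}$ be the set of pointed curves $(X,\bz)$ that carry a nonzero residueless differential with all its zeroes in $\bz$ and with at most $N$ poles, counted with multiplicity. It is a finite union of images of algebraic varieties, so it is constructible. It is invariant under relabeling $\bz$.

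\begin{lemma}\label{lm:resless}
Suppose that $\Res\omega_s$ is constant and $\ell(\omega_s)$ is not. Then $(X,\bz)\in\cS_N$ for $N=\sum_jb_j$.
\end{lemma}

\begin{proof}
The rational function $\ell(\omega_s)$ vanishes at some $s_0\in B$. Then $\lambda(s_0)=0$ in Lemma~\ref{lm:extend}. Let $\delta$ be a small circle around a point of $X$. For $s\ne s_0$ near $s_0$, the integral $\int_\delta\omega_s$ is the sum of a fixed set of entries of $\Res\omega_s$, so it is constant. It equals $\lambda(s)\int_\delta\eta_s$, which tends to zero. Therefore $\int_\delta\eta_s=0$ for $s\neq s_0$, and by continuity also for $s=s_0$. So $\eta_{s_0}$ is residueless. Its divisor is $D_{s_0}$.
\end{proof}

\subsection{The dimension of the image}

\begin{proposition}\label{prop:lower}
We have $\dim Y\ge\dim M-\rho-1$. If equality holds, then a general point of $Y$ lies in $\cS_N$ for $N=\sum_jb_j$.
\end{proposition}

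\begin{proof}
Let $L\to Y$ be the $(a_1+1)$-st power of the cotangent line bundle at $z_1$. The leading coefficient at $z_1$ and the residues define a morphism $\Phi\colon M\to L\times R$. By Lemma~\ref{lm:rigid}, no curve in a fiber of $\Phi$ passes through the point given by Lemma~\ref{lm:real}. So this point is isolated in its fiber. As $M$ is irreducible, $\Phi$ is generically finite onto its image, and $\dim M\le\dim Y+1+\rho$.

Suppose that equality holds, and let $x\in M$ be general. The fiber of $(\pi,\Res)\colon M\to Y\times R$ through $x$ contains an irreducible curve through $x$. The function $\ell$ is nonconstant on this curve, since $x$ is isolated in its fiber of $\Phi$. Lemma~\ref{lm:resless} gives $\pi(x)\in\cS_N$.
\end{proof}

\section{Logarithmic differentials with constant periods}\label{sec:log}

In this section, we turn the equations of $M$ into conormal vectors of $Y$. Fix a smooth connected variety $M^\circ$, \'etale over the smooth locus of $M$, that carries a universal family. The spaces $T$ and $T_0$ form local systems on $M^\circ$. We shrink $M^\circ$ or pass to a finite \'etale cover when convenient.

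\subsection{The fixed part}

Let $\bq$ be a finite set of disjoint sections of the universal curve over $M^\circ$. The groups $H^1(X\setminus\bq;\QQ)$ form an admissible variation of mixed Hodge structure, with $F^1=H^0(K_X(\bq))$. We use two standard facts.

The first is the theorem of the fixed part \cite{SZ}, \cite[Chapter 14]{PS}. The monodromy invariants $I\subset H^1(X\setminus\bq;\QQ)$ form a mixed Hodge substructure, and its Hodge filtration does not depend on the point of $M^\circ$.

The second is Griffiths' formula. Let $\xi\in H^1(T_X(-\bq))$ be the Kodaira--Spencer class of a tangent vector, and let $\theta$ be a local section of $F^1$. Then the derivative of $\theta$ along this vector, taken modulo $F^1$, is $\xi\cup\theta\in H^1(\cO_X)$.

\begin{lemma}\label{lm:fixed}
Let $W=I_\CC\cap H^0(K_X(\bq))$.
\begin{itemize}
\item[(a)] The spaces $W$ and $I_\CC$ have the same image under the residue map.
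\item[(b)] If $\theta\in W$ and $\beta\in H^0(K_X)$, then $\beta\theta\in H^0(K_X^2(\bq))$ annihilates the image of the Kodaira--Spencer map.
\item[(c)] If $W\cap H^0(K_X)=0$, then $W=I_\CC$. In that case every integral class in $I$ is the class of $\frac1{2\pi i}d\log F$ for a rational function $F$ with divisor supported on $\bq$.
\end{itemize}
\end{lemma}

\begin{proof}
The residue map is a morphism to a Hodge structure of type $(1,1)$, so (a) follows from strictness. For (b), the flat extension of $\theta$ stays in $F^1$. Hence $\xi\cup\theta=0$, and $\langle\xi,\beta\theta\rangle=\langle\xi\cup\theta,\beta\rangle=0$.

In (c), the Hodge structure $I\cap H^1(X;\QQ)$ has weight one and no $(1,0)$-part, so it is zero. Thus $I$ has type $(1,1)$, and $I_\CC=W$. If $\theta\in W$ has integral periods, take $F=\exp(2\pi i\int\theta)$.
\end{proof}

\subsection{Products of differentials}

For spaces $V,W$ of meromorphic differentials on $X$, let $V\cdot W$ be the span of their products. Part (a) of the next lemma is the classical lemma of Hopf. The other parts describe its equality case.

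\begin{lemma}\label{lm:hopf}
Let $V,W$ be nonzero and finite-dimensional, and let $w=\dim W$.
\begin{itemize}
\item[(a)] We have $\dim V\cdot W\ge\dim V+w-1$.
\item[(b)] If $X$ is non-hyperelliptic of genus $g\ge3$ and $w\ge2$, then $\dim H^0(K_X)\cdot W\ge g+w$.
\item[(c)] Suppose that $g\ge2$, that $x\colon X\to\PP^1$ has degree two, and that $\dim H^0(K_X)\cdot W=g+w-1$. Then $W=\theta P_{w-1}$ for some $\theta$, where $P_j$ is the space of polynomials in $x$ of degree at most $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a point of $X$. The elements of $W$ whose order at this point is not the minimal one form a hyperplane $W'$. Comparing orders gives $V\cdot W'\subsetneq V\cdot W$. This proves (a) by induction, and it reduces (b) to the case $w=2$.

In that case write $W=\langle\theta,\varphi\theta\rangle$, and let $D$ be the polar divisor of $\varphi$. Then $H^0(K_X)\cap\varphi H^0(K_X)=\varphi H^0(K_X(-D))$. Since $\deg D\ge2$ and $K_X$ is very ample, this space has dimension at most $g-2$. So $\dim H^0(K_X)\cdot W\ge g+2$.

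In (c) we have $H^0(K_X)=\beta_0P_{g-1}$ for some $\beta_0$. Every inclusion in the chain $W\subset P_1W\subset\dots\subset P_{g-1}W$ is strict, so $\dim(W+xW)=w+1$. We show by induction on $w$ that this equality implies $W=\theta P_{w-1}$. The case $w=1$ is clear. For $w\ge2$, the space $W_1=W\cap x^{-1}W$ has dimension $w-1$. The space $W_1+xW_1$ lies in $W$ and is larger than $W_1$, so it equals $W$. By induction $W_1=\theta P_{w-2}$, and the claim follows.
\end{proof}

\subsection{The conormal space of the image}

Let $M$ have full rank, and let $E\subset H_1(X,\bz;\CC)$ be the annihilator of $T_0$. It has dimension $k$. We regard $E$ as a subspace of $H^1(X\setminus\bz;\CC)$ by Poincar\'e duality, which identifies the boundary map with the residue map.

\begin{proposition}\label{prop:equal}
Let $g\ge1$, and let $M$ have full rank with $k\ge1$. At a general point of $M$ the following hold.
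\begin{itemize}
\item[(a)] The space $E$ is the space of all monodromy invariants in $H^1(X\setminus\bz;\CC)$. It lies in $H^0(K_X(\bz))$ and is spanned by differentials $d\log F$.
\item[(b)] The conormal space of $Y$ in $\cM_{g,m}$ is $H^0(K_X)\cdot E$, and its dimension is $g+k-1$.
\item[(c)] The pointed curve $(X,\bz)$ lies in $\cS_N$ for $N=\sum_j b_j$.
\end{itemize}
\end{proposition}

\begin{proof}
Full rank means that $E\cap H_1(X;\CC)=0$. So the boundary map embeds the local system $E$ in the trivial local system $\CC^m$. Hence $E\subset I_\CC$, where we apply Lemma~\ref{lm:fixed} with $\bq=\bz$. By part (a) of that lemma, the residues of elements of $W$ span a space of dimension at least $k$. By \eqref{eq:dim} and Proposition~\ref{prop:lower}, we have $\dim Y\ge2g+m-2-k$. Together with Lemma~\ref{lm:hopf}(a) and Lemma~\ref{lm:fixed}(b), this gives
\[
g+k-1\ \le\ g+\dim W-1\ \le\ \dim H^0(K_X)\cdot W\ \le\ \codim Y\ \le\ g+k-1 .
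\]
So equality holds throughout. From $\dim W=k$ we see that the residue map is injective on $W$. Lemma~\ref{lm:fixed}(c) then gives $E=I_\CC=W$, which proves (a). Part (b) follows from the chain of equalities. Part (c) is the equality case of Proposition~\ref{prop:lower}.
\end{proof}

\section{Hyperelliptic curves and double covers}\label{sec:hyp}

In this section, we treat families with an involution $\iota$. Let $X/\iota$ have genus $h$, let $\iota$ have $\nu$ fixed points, and let $\bq$ be an invariant set containing exactly $e$ orbits of size two. The Kodaira--Spencer map of such a family takes values in the invariant part of $H^1(T_X(-\bq))$. This is the tangent space of $\cM_{h,\nu+e}$, so
\begin{equation}\label{eq:inv}
\dim H^1(T_X(-\bq))^+=3h-3+\nu+e .
\end{equation}
Its dual is $H^0(K_X^2(\bq))^+$.

\subsection{Hyperelliptic curves}

The first assertion of Theorem~\ref{thm:hyp} is Theorem~\ref{thm:main}, whose proof does not use the present section. So we assume here that all curves in $M$ are hyperelliptic.

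\begin{proof}[Proof of Theorem~\ref{thm:hyp}(i)]
By Proposition~\ref{prop:equal} and Lemma~\ref{lm:hopf}(c), we have $E=\theta P_{k-1}$, and the conormal space of $Y$ is $\beta_0\theta P_{g+k-2}$. This space contains the conormal space of the hyperelliptic locus, which consists of the anti-invariant holomorphic quadratic differentials and has dimension $g-2>0$. Since $\beta_0$ is anti-invariant, $\theta$ is invariant. So every element of $E$ is pulled back from a logarithmic differential on $\PP^1$.

Let $\bz'\subset\bz$ be the set of poles of elements of $E$. It is invariant, say with $l+1$ orbits. The space $H^1(X\setminus\bz';\CC)^+$ has dimension $l$ and contains $E$, so $k\le l$. On the other hand, each orbit imposes one condition on a pointed hyperelliptic curve. Therefore
\[
g+k-1=\codim Y\ge(g-2)+(l+1).
\]
Hence $l=k$, and $E$ is the whole invariant part. Under Poincar\'e duality, it is spanned by the cycles $\gamma+\iota\gamma$.
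\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}(ii)]
Let $G=\omega/\iota^*\omega$, and suppose that $G$ is nonconstant at a general point of $M$. Let $\bq$ be the union of $\bz\sqcup\bp$ with its image under $\iota$. After shrinking $M^\circ$, this is a set of disjoint sections. By (i), it contains $e\le m-(k+1)+n$ orbits of size two.

The differential $d\log G$ has periods in $2\pi i\ZZ$, so its class is flat and monodromy invariant. It is anti-invariant, since $G\circ\iota=1/G$. By Lemma~\ref{lm:fixed}(b), the products $\beta\,d\log G$ form a $g$-dimensional subspace of $H^0(K_X^2(\bq))^+$ that annihilates the image of the Kodaira--Spencer map. The pointed curve $(X,\bq)$ determines $\omega$ up to scale, so this map has rank $\dim M-1$ at a general point. By \eqref{eq:inv},
\[
2g+m-2+\rho-k\le(2g-1+e)-g\le g+m-2-k+n .
\]
This gives $\rho\le n-g$, contrary to the hypothesis. So $G$ is constant, and $\iota^*\omega=\pm\omega$. With the plus sign, $T_0$ would map into $H^1(X;\CC)^+=0$, which contradicts full rank.
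\end{proof}

\subsection{Quadratic differentials}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Take $\bq=\bz$. The number of singularities of odd order is $\nu\ge6$, and the space $V=H^0(K_X)^-$ has dimension $r=h-1+\nu/2$. The locus $\widetilde{\mathcal Q}$ is locally modeled on $H^1(X\setminus\bp,\bz;\CC)^-$, so $\widetilde{\mathcal Q}\cap\cH(\mu^R)$ has dimension $2r+e+\rho$. Suppose that $M$ has codimension $k'\ge1$ in it.

The annihilator of $T_0$ in $H_1(X,\bz;\CC)^-$ has dimension $k'$, and by hypothesis the boundary map is injective on it. So it consists of monodromy invariants. The space $W$ of Lemma~\ref{lm:fixed} is stable under $\iota$, and part (a) of that lemma gives $\dim W^-\ge k'$. By part (b) and Lemma~\ref{lm:hopf}(a), the space $V\cdot W^-\subset H^0(K_X^2(\bz))^+$ annihilates the tangent space of $Y$ and has dimension at least $r+k'-1$. Proposition~\ref{prop:lower} and \eqref{eq:inv} now give
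\[
2r+e-k'-1\le\dim Y\le(3h-3+\nu+e)-(r+k'-1).
\]
Substituting the value of $r$ yields $\nu\le4$, a contradiction.
\end{proof}

\section{Non-hyperelliptic linear subvarieties}\label{sec:nonhyp}

In this section, we prove the remaining results of the introduction. We use the following proposition, whose proof is given in Section~\ref{sec:DR}.

\begin{proposition}\label{prop:DR}
Let $g\ge3$ and $c\in\ZZ^m$. Let $Y\subset\cM_{g,m}$ be an irreducible subvariety of codimension $g$. Suppose that a general $(X,\bz)\in Y$ carries a rational function $F$ with divisor $\sum_ic_iz_i$, of degree $d\ge3$, which is not a proper power. Then for every $N$, a general point of $Y$ does not lie in $\cS_N$.
\end{proposition}

\subsection{Arbitrary residue conditions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A general curve in $M$ is non-hyperelliptic. Suppose that $k\ge1$. By Proposition~\ref{prop:equal}(b) and Lemma~\ref{lm:hopf}(b), we have $k=1$, and so $\codim Y=g$. By Proposition~\ref{prop:equal}(a), the integral classes in $E$ form an infinite cyclic group. A generator is the class of $\frac1{2\pi i}d\log F$, where $F$ is not a proper power. The degree of $F$ is at least three, since $X$ is non-hyperelliptic. Now Proposition~\ref{prop:DR} contradicts Proposition~\ref{prop:equal}(c). Hence $k=0$.
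\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dom}]
Since $M^\circ$ dominates $\cM_g$, its monodromy has finite index in $\mathrm{Sp}(2g,\ZZ)$. So it acts irreducibly on $H^1(X;\CC)$, and the image of $T_0$ is either everything or zero. In the first case Theorem~\ref{thm:main} applies.

In the second case, $\Res$ is injective on the image of $T$ in $H^1(X\setminus\bp;\CC)$. So this image consists of monodromy invariants, and it contains the class of $\omega$. Since $H^1(X;\CC)$ has no nonzero invariants, Lemma~\ref{lm:fixed}(c) applies with $\bq=\bp$. Hence $\omega$ has the same periods as some combination $\sum_j\lambda_j\,d\log F_j$, and the difference is exact.
\end{proof}

\subsection{Many free residues}

Here we remember the poles, and we multiply $E$ by a larger space of differentials.

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Since $n-1\ge\rho>n/2$, we have $n\ge3$. Suppose that $k\ge1$. Every $\theta\in E$ is a linear combination, with constant coefficients, of differentials $d\log F$ with poles in $\bz$. For $g\ge1$ this is Proposition~\ref{prop:equal}(a). For $g=0$ it holds for every class in $H^1(X\setminus\bz;\CC)$. The ratios $F(p_j)/F(p_1)$ are invertible regular functions on $M^\circ$. So for each $r\in R$,
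\[
\alpha_r=\sum_jr_j\,d\Bigl(\int_{p_1}^{p_j}\theta\Bigr)
\]
is a logarithmic $1$-form on $M^\circ$. We claim that $\alpha_r=0$.

Identify $H_1(X\setminus\bp,\bz;\CC)$ with $H^1(X\setminus\bz,\bp;\CC)$. The local system $\Ann T$ maps onto $E$. The kernel is the space $R^\perp$ of combinations of loops around the poles that annihilate $R$. So $\theta$ has a monodromy invariant flat lift $\tilde\theta$ in $H^1(X\setminus\bz,\bp;\CC)/R^\perp$. Integrating the differential $\theta$ along paths between the poles gives a second lift, which is holomorphic and single-valued. The difference of the two lifts is a holomorphic function $M^\circ\to R^*$. Its value on $r$ has differential $\alpha_r$. An exact logarithmic $1$-form is zero \cite[Section 3.2]{De}, and the claim follows.

Let $V\subset H^0(K_X(\bp))$ be the space of differentials with residue vector in $R$. It has dimension $g+\rho$. Let $\xi\in H^1(T_X(-\bz-\bp))$ be the Kodaira--Spencer class of a tangent vector $v$ to $M^\circ$. By Griffiths' formula for $H^1(X\setminus\bz,\bp)$, the derivative of $\theta$ along $v$ projects to $\xi\cup\theta\in H^1(\cO_X(-\bp))$. The absolute periods of $\theta$ are constant. So the pairing of this class with a differential $\beta\in V$ with residue vector $r$ is a constant multiple of $\alpha_r(v)=0$.

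Thus $V\cdot E$ is conormal to the image of $M$ in $\cM_{g,m+n}$. That image has dimension $\dim M-1$. By Lemma~\ref{lm:hopf}(a),
\[
g+\rho+k-1\le(3g-3+m+n)-(2g+m-2+\rho-k).
\]
This says $2\rho\le n$, a contradiction.
\end{proof}

\section{Double ramification loci}\label{sec:DR}

In this section, we prove Proposition~\ref{prop:DR}. We first identify $Y$ with a Hurwitz locus. We then find in its boundary a family of trigonal curves that is too large for all of its members to carry a residueless differential with a single zero.

Let $u$ and $v$ be the numbers of distinct zeroes and poles of $F$, and put $b=2g-2+u+v$. By the Riemann--Hurwitz formula, $b$ is the total ramification of $F$ over $\CC^*$.

\subsection{The Hurwitz space}

We use the following theorem of Wajnryb.

\begin{theorem}[\cite{Wa}]\label{thm:waj}
Fix $d$, two partitions of $d$, and a number $b\ge1$. Consider the degree $d$ covers of $\PP^1$ with monodromy group $S_d$ that have two fibers with the given ramification profiles, $b$ simple branch points, and no other branching. The Hurwitz space of these covers is irreducible if it is nonempty.
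\end{theorem}

\begin{lemma}\label{lm:hurwitz}
Let $F'\colon X'\to\PP^1$ be any cover with monodromy group $S_d$, with the same profiles as $F$ over $0$ and $\infty$, and with $b$ simple branch points in $\CC^*$. Mark the zeroes and poles of $F'$ and any $m-u-v$ further points. For a suitable labeling, this pointed curve lies in $Y$.
\end{lemma}

\begin{proof}
A general point of $Y$ is determined, up to finitely many choices, by the branch values of $F$ in $\CC^*$ modulo scaling and by the $m-u-v$ points $z_i$ with $c_i=0$. There are at most $b$ such branch values, and
\[
\dim Y=2g-3+m=(b-1)+(m-u-v).
\]
So there are exactly $b$ of them, and each is simple.

Suppose that $F=F_2\circ F_1$, where both maps have degree at least two. A branch value of $F_2$ in $\CC^*$ would not be a simple branch value of $F$. So $F_2$ is branched only over $0$ and $\infty$, and $F$ is a proper power, contrary to the hypothesis. The monodromy group of $F$ is therefore primitive. It contains a transposition, so it is $S_d$.

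By Theorem~\ref{thm:waj}, the pointed curves in the statement form an irreducible family once the labels are forgotten. This family has dimension at most $\dim Y$, and it contains a general point of $Y$. So its closure is the image of $Y$.
\end{proof}

\subsection{A trigonal degeneration}

Put $h=g-1\ge2$.

\begin{lemma}\label{lm:trig}
There is a subvariety of $\cM_{h,1}$ of dimension $2h$ whose general point $(X_0,q)$ has the following property. Some stable curve in the closure of $Y$ in $\overline{\cM}_{g,m}$ has $X_0$ as a component, where $X_0$ contains no marked point and meets the rest of the curve only at $q$.
\end{lemma}

\begin{proof}
We multiply permutations from left to right. Let $\sigma=(1\,2\,\dots\,d)$. The product $\sigma\cdot(12)$ fixes $1$ and permutes the other letters cyclically. Since $d\ge3$, it follows that $\sigma'=\sigma\cdot(12)(13)$ is a $d$-cycle. A $d$-cycle can be cut into $j$ cycles of prescribed lengths by $j-1$ transpositions. So we can write
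\[
\sigma=\sigma_0\tau_1\cdots\tau_{u-1},\qquad(\sigma')^{-1}=\tau'_1\cdots\tau'_{v-1}\sigma_\infty ,
\]
where the $\tau_i$ and $\tau_i'$ are transpositions, and the cycle types of $\sigma_0$ and $\sigma_\infty$ are the profiles of $F$ over $0$ and $\infty$. The tuple
\[
\bigl(\sigma_0,\ \tau_1,\dots,\tau_{u-1},\ \underbrace{(12),\dots,(12),(13)}_{2g\text{ entries}},\ \tau'_1,\dots,\tau'_{v-1},\ \sigma_\infty\bigr)
\]
has product one, and there are $b$ transpositions between $\sigma_0$ and $\sigma_\infty$. The group it generates contains $\sigma$ and $(12)$, so it is $S_d$. By Lemma~\ref{lm:hurwitz}, the covers with this monodromy give points of $Y$.

Choose distinct numbers $w_1,\dots,w_{2g}\in\CC$. Place the $2g$ branch values of the middle block at the points $1+\varepsilon w_i$. Keep the other branch values, and the images of all marked points, fixed and away from $1$. As $\varepsilon\to0$, the covers converge to an admissible cover \cite{HM}. Its target has a new component $\PP^1$ containing the $w_i$, attached at $\infty$.

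Over this component lie $d-3$ sheets of degree one and a connected triple cover $X_0$. The latter is simply branched over the $w_i$. It has a single point $q$ over $\infty$, since the product of the block is a $3$-cycle. By Riemann--Hurwitz, its genus is $g-1=h$. It contains no marked point, and it meets the rest of the curve only at $q$. This remains true after stabilization.

Since $h\ge2$, we have $h^0(\cO_{X_0}(3q))=2$. So $(X_0,q)$ determines the set of the $w_i$ up to an affine transformation. The pairs $(X_0,q)$ obtained in this way therefore form a family of dimension $2g-2=2h$.
\end{proof}

\subsection{Limits of residueless differentials}

\begin{proof}[Proof of Proposition~\ref{prop:DR}]
Since $\cS_N$ is constructible, it suffices to show that it contains no dense open subset of $Y$. Suppose that it does, and take a stable curve as in Lemma~\ref{lm:trig}. It is the central fiber of an algebraic one-parameter family of stable pointed curves, with local parameter $s$, whose general fiber lies in $Y\cap\cS_N$. After a finite base change, the general fibers carry an algebraic family of nonzero residueless differentials $\eta_s$, with all zeroes in $\bz$ and with at most $N$ poles.

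The total space is smooth along $X_0\setminus\{q\}$. Multiplying by a power of $s$, we may assume that $\eta_s$ restricts to a nonzero meromorphic differential $\eta_0$ on $X_0$. The sections $z_i$ do not meet $X_0$. So the divisor of the family has no positive part near $X_0\setminus\{q\}$. Hence $\eta_0$ has no zeroes and at most $N$ poles on $X_0\setminus\{q\}$.

Each residue of $\eta_0$ on $X_0\setminus\{q\}$ is a limit of sums of residues of $\eta_s$, so it vanishes. Since $2h-2>0$, the differential $\eta_0$ has a zero, which must be $q$. Thus $\eta_0$ is a residueless differential whose only zero is $q$.

Such differentials belong to finitely many generalized strata, each with $m=1$ and $R=0$. By \eqref{eq:dim}, each of these has dimension $2h$. Scaling the differential does not change the pointed curve, so their images in $\cM_{h,1}$ have dimension at most $2h-1$. This contradicts Lemma~\ref{lm:trig}.
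\end{proof}

\begin{thebibliography}{99}

\bibitem{Ap} {\sc P.~Apisa}, {\em $\mathrm{GL}_2\RR$-invariant measures in marked strata: generic marked points, Earle--Kra for strata, and illumination}, Geom. Topol., 24 (2020), pp.~373--408.

\bibitem{AW} {\sc P.~Apisa and A.~Wright}, {\em High rank invariant subvarieties}, Ann. of Math., 198 (2023), pp.~657--726.

\bibitem{Be1} {\sc F.~Benirschke}, {\em The boundary of linear subvarieties}, J. Eur. Math. Soc., 25 (2023), pp.~4521--4582.

\bibitem{Be2} {\sc F.~Benirschke}, {\em Bi-algebraic geometry of strata of differentials in genus zero}, arXiv:2310.07523.

\bibitem{BDG} {\sc F.~Benirschke, B.~Dozier, and S.~Grushevsky}, {\em Equations of linear subvarieties of strata of differentials}, Geom. Topol., 26 (2022), pp.~2773--2830.

\bibitem{Bo} {\sc C.~Boissy}, {\em Connected components of the strata of the moduli space of meromorphic differentials}, Comment. Math. Helv., 90 (2015), pp.~255--286.

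\bibitem{De} {\sc P.~Deligne}, {\em Th\'eorie de Hodge II}, Publ. Math. IH\'ES, 40 (1971), pp.~5--57.

\bibitem{EMM} {\sc A.~Eskin, M.~Mirzakhani, and A.~Mohammadi}, {\em Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\RR)$ action on moduli space}, Ann. of Math., 182 (2015), pp.~673--721.

\bibitem{Fi} {\sc S.~Filip}, {\em Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math., 183 (2016), pp.~681--713.

\bibitem{GK} {\sc S.~Grushevsky and I.~Krichever}, {\em The universal Whitham hierarchy and the geometry of the moduli space of pointed Riemann surfaces}, Surv. Differ. Geom., 14 (2009), pp.~111--129.

\bibitem{HM} {\sc J.~Harris and D.~Mumford}, {\em On the Kodaira dimension of the moduli space of curves}, Invent. Math., 67 (1982), pp.~23--86.

\bibitem{LW} {\sc M.~Lee and Y.~M. Wong}, {\em Connected components of generalized strata of meromorphic differentials with residue conditions}, arXiv:2504.20165.

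\bibitem{MW} {\sc M.~Mirzakhani and A.~Wright}, {\em Full-rank affine invariant submanifolds}, Duke Math. J., 167 (2018), pp.~1--40.

\bibitem{Mo1} {\sc M.~M\"oller}, {\em Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math., 165 (2006), pp.~633--649.

\bibitem{Mo2} {\sc M.~M\"oller}, {\em Linear manifolds in the moduli space of one-forms}, Duke Math. J., 144 (2008), pp.~447--487.

\bibitem{MM} {\sc M.~M\"oller and S.~Mullane}, {\em Teichm\"uller curves in hyperelliptic components of meromorphic strata}, with an appendix by B.~Bakker and S.~Mullane, arXiv:2305.03309.

\bibitem{PS} {\sc C.~Peters and J.~Steenbrink}, {\em Mixed Hodge Structures}, Springer, 2008.

\bibitem{SZ} {\sc J.~Steenbrink and S.~Zucker}, {\em Variation of mixed Hodge structure I}, Invent. Math., 80 (1985), pp.~489--542.

\bibitem{Wa} {\sc B.~Wajnryb}, {\em Orbits of Hurwitz action for coverings of a sphere with two special fibers}, Indag. Math., 7 (1996), pp.~549--558.

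\bibitem{Ya} {\sc R.~Yang}, {\em Rank and rel in strata of Abelian differentials}, arXiv:2611.25118.

\end{thebibliography}

\end{document}
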